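\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{Id}

\title{Hypercomplex nilmanifolds with holonomy $\SL(n,\HH)$}
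\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact hypercomplex manifolds whose Obata connection has holonomy group equal to $\SL(n,\HH)$, for $n=22$ and for every $n\ge 40$. They are nilmanifolds, defined by a presentation whose main ingredients are a family of commuting nilpotent endomorphisms and a vector-valued $2$-form. Their Lie algebras are spanned over $\HH$ by commutators, so they also disprove the $\HH$-solvability conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Once a group is known to be the holonomy of a torsion-free connection, a basic problem is to realize it on a compact manifold. We consider this problem in hypercomplex geometry. A \textit{hypercomplex structure} on a manifold of real dimension $4n$ is a triple of integrable complex structures satisfying the quaternionic relations. It is preserved by a unique torsion-free connection, the \textit{Obata connection} \cite{Ob}, whose holonomy group lies in $\GL(n,\HH)$.

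The groups $\mathrm{Sp}(n)$, $\SL(n,\HH)$ and $\GL(n,\HH)$ all appear in the classification of irreducible torsion-free holonomies \cite{MS}. The first is realized by compact hyperk\"ahler manifolds in every dimension \cite{Be}. For the last, Soldatenkov \cite{So} proved that $\mathrm{SU}(3)$ has holonomy $\GL(2,\HH)$, and Brienza, Fowdar, Gentili and Vezzoni \cite{BFGV} found a structure on $\mathrm{SU}(5)$ with holonomy $\GL(6,\HH)$.

The group $\SL(n,\HH)$ is the hypercomplex counterpart of the Calabi--Yau holonomy $\mathrm{SU}(n)$, see \cite{Ve}. Many compact manifolds have holonomy \textit{contained} in it. This holds for all nilmanifolds with invariant hypercomplex structure, by Barberis, Dotti and Verbitsky \cite{BDV}, and for simply connected examples due to Swann \cite{Sw}. As far as we know, no compact manifold has been shown to have holonomy \textit{equal} to $\SL(n,\HH)$, for any $n\ge2$.

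The results on nilmanifolds and solvmanifolds have so far pointed to much smaller groups. The Obata connection is flat in the almost abelian case \cite{AB}, and its holonomy algebra is abelian in the $2$-step nilpotent case \cite{ABB}. Moreover, there is a conjecture which would make the holonomy reducible on every nilmanifold with $n\ge2$. For a hypercomplex Lie algebra $\g$, set $\g_0:=\g$ and let $\g_{j+1}:=\HH[\g_j,\g_j]$ be the quaternionic span of $[\g_j,\g_j]$. Following Gorginyan \cite{Go1}, $\g$ is called \textit{$\HH$-solvable} if $\g_j=0$ for some $j$. The \textit{$\HH$-solvability conjecture} states that every nilpotent hypercomplex Lie algebra has this property. Its analogue for a single complex structure follows from a theorem of Salamon \cite{Sa}. The conjecture has been proved when the Obata connection is flat \cite{Go2} and when $\g$ is $2$-step nilpotent \cite{ABB}.

\smallskip
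Our purpose is to realize $\SL(n,\HH)$ in all but finitely many dimensions, and to disprove this conjecture.

\begin{maintheorem}
Let $n=22$ or $n\ge40$. There is a nilpotent hypercomplex Lie algebra $\g$ of real dimension $4n$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{T1} The simply connected Lie group $G$ with Lie algebra $\g$ has a cocompact lattice.
\item\label{T2} For every lattice $\Gamma\subset G$, the holonomy group and the restricted holonomy group of the Obata connection of $\Gamma\backslash G$ are both equal to $\SL(n,\HH)$.
\item\label{T3} $\HH[\g,\g]=\g$. In particular, $\g$ is not $\HH$-solvable.
\end{enumerate}
\end{maintheorem}

The method has a parallel in the work of Mainenti and Moroianu \cite{MM}. They encode an almost abelian Lie algebra with complex structure by a \textit{presentation} $(\lambda,v,A)$, and turn geometric conditions into equations for the derivation $A^*$ induced on forms. For instance, the pluriclosed condition becomes $(\lambda+A^*)A^*\omega=0$, and the positivity of $\omega$ then forces $A$ to be diagonalizable \cite[Proposition 4.4]{MM}.

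We use a presentation made of commuting nilpotent endomorphisms $P_\sigma$ and a $2$-form $\kappa$. The Jacobi identity reduces to the same quadratic equation, namely
\[
P_\sigma^*P_\tau^*\kappa=0 .
\]
Since $\kappa$ is not required to be positive, there are now solutions with non-trivial Jordan blocks, and these are the ones we need. For such solutions, the $P_\sigma$ are simultaneously strictly triangular, and so are their $\kappa$-adjoints, but not in the same basis. In the Lie bracket the two families act on different subspaces, so the Lie algebra is nilpotent. The quaternionic structure identifies these subspaces, so the Obata connection involves both families at once and can be irreducible.

Two ingredients are borrowed. The shape of the bracket \eqref{bracket} comes from Tits' construction of Lie algebras from Jordan algebras \cite{Ti}. The central term of our bracket is an algebraic instance of Swann's twist \cite{Sw}.

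\smallskip
The paper is organized as follows. In Section \ref{secPre} we describe a class of hypercomplex Lie algebras by three products on a real vector space, and give a criterion for their holonomy to be $\SL(n,\HH)$. In Section \ref{secPres} we associate such a Lie algebra to every presentation. In Section \ref{secHol} we compute its holonomy under some non-degeneracy assumptions. In Section \ref{secEx} we construct presentations satisfying these assumptions and conclude the proof of the Main Theorem. A lemma on Jordan algebras of matrices is proved in the Appendix.

\section{Preliminaries on hypercomplex Lie algebras}\label{secPre}

\subsection{Hypercomplex structures defined by three products}

We write $\HH=\R\oplus\R^3$. The letters $e,f,g$ always denote elements of $\R^3$, so that $ef=-\ip ef+e\times f$.

Let $V$ be a real vector space of dimension $n$, and let $\g:=V\otimes_\R\HH$. We abbreviate $u\otimes q$ to $uq$ and identify $V$ with $V\otimes1$. For every unit vector $e$, the formula $J_e(uq):=u(eq)$ defines an almost complex structure on $\g$, and $J_i,J_j,J_k$ satisfy the quaternionic relations. If $r_q$ denotes right multiplication by $q$ on $\HH$, the endomorphisms of $\g$ commuting with all the $J_e$ are the sums of operators $S\otimes r_q$, with $S\in\End(V)$. Those of real trace zero form the Lie algebra
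\begin{equation}\label{sl}
\sll(n,\HH)=\big(\sll(V)\otimes\id\big)\oplus\big(\End(V)\otimes r_{\R^3}\big)
\end{equation}
of the connected Lie group $\SL(n,\HH)$. This Lie algebra is simple.

Consider three bilinear products $V\times V\to V$: an arbitrary one $u\cdot v$, a symmetric one $u\circ v$, and a skew-symmetric one $\{u,v\}$. They define a skew-symmetric bracket on $\g$ by
\begin{equation}\label{bracket}
\begin{aligned}
[u,v]&=u\cdot v-v\cdot u+\{u,v\},\\
[u,vf]&=(u\cdot v)f,\\
[ue,vf]&=(u\circ v)(e\times f)+\ip ef\{u,v\}.
\end{aligned}
\end{equation}
For $u\in V$ we also define $M_u,N_u\in\End(V)$ by
\begin{equation}\label{MN}
M_uv:=u\circ v+\{u,v\},\qquad N_uv:=u\cdot v-\tfrac12M_vu.
\end{equation}

\begin{lemma}\label{obata}
If \eqref{bracket} satisfies the Jacobi identity, then $(J_i,J_j,J_k)$ is a hypercomplex structure on the Lie algebra $\g$. Its Obata connection is given by
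\[
\nabla_u=N_u\otimes\id,\qquad \nabla_{ue}=-\tfrac12M_u\otimes r_e .
\]
\end{lemma}

\begin{proof}
These operators commute with every $J_e$, so they define a left-invariant connection preserving the $J_e$. Using $M_uv+M_vu=2\,u\circ v$ and $M_uv-M_vu=2\{u,v\}$, we find
\begin{align*}
\nabla_uv-\nabla_vu&=u\cdot v-v\cdot u+\{u,v\},\\
\nabla_u(vf)-\nabla_{vf}u&=\big(N_uv+\tfrac12M_vu\big)f=(u\cdot v)f,\\
\nabla_{ue}(vf)-\nabla_{vf}(ue)&=-\tfrac12(M_uv)(fe)+\tfrac12(M_vu)(ef)\\
&=(u\circ v)(e\times f)+\ip ef\{u,v\}.
\end{align*}
Hence $\nabla$ is torsion-free. An almost complex structure which is parallel for a torsion-free connection is integrable, and the uniqueness of the Obata connection gives the last claim.
\end{proof}

\subsection{A criterion for full holonomy}

A \textit{Jordan subalgebra} of $\End(V)$ is a linear subspace closed under the product $S*T:=ST+TS$. We denote by $\M$ the smallest Jordan subalgebra containing all the $M_u$.

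We will use the following classical fact \cite[Chapter II, Theorem 11.8]{KN}. The holonomy algebra of a left-invariant connection $\nabla$ on a connected Lie group is the smallest subspace of $\End(\g)$ which contains the curvature operators $[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ and is stable under commutators with all the $\nabla_x$.

\begin{proposition}\label{criterion}
Assume that \eqref{bracket} defines a nilpotent Lie algebra $\g$, that $\tr N_u=0$ for all $u\in V$, and that $\M=\End(V)$. Let $G$ be the simply connected Lie group of $\g$, and let $\Gamma\subset G$ be a discrete subgroup. Then the holonomy group and the restricted holonomy group of the Obata connection of $\Gamma\backslash G$ are equal to $\SL(n,\HH)$.
\end{proposition}

\begin{proof}
Let $\mathfrak l$ be the Lie algebra generated by the operators $\nabla_x$, $x\in\g$. By Lemma \ref{obata} and the assumption on the traces, $\mathfrak l\subset\sll(n,\HH)$. For orthonormal $e,f$ and $S,T\in\End(V)$ we have
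\begin{equation}\label{comm}
[S\otimes r_e,T\otimes r_f]=-(S*T)\otimes r_{e\times f},\qquad
[S\otimes r_e,T\otimes r_e]=-[S,T]\otimes\id .
\end{equation}
By the first identity, the set of all $S$ such that $S\otimes r_{\R^3}\subset\mathfrak l$ is a Jordan subalgebra. It contains the $M_u$, so it equals $\End(V)$. The second identity then gives $\sll(V)\otimes\id\subset\mathfrak l$. Thus $\mathfrak l=\sll(n,\HH)$ by \eqref{sl}.

By the fact recalled above, the holonomy algebra is an ideal of $\mathfrak l$. If it were zero, $x\mapsto\nabla_x$ would be a representation of $\g$, and $\mathfrak l$ would be nilpotent. Since $\mathfrak l$ is simple, the holonomy algebra is therefore $\sll(n,\HH)$, and the restricted holonomy group is $\SL(n,\HH)$.

Finally, the left-invariant vector fields trivialize the tangent bundle of $\Gamma\backslash G$, and in this trivialization the connection form takes values in $\sll(n,\HH)$. Hence parallel transport along every loop belongs to $\SL(n,\HH)$.
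\end{proof}

\section{Presentations}\label{secPres}

\subsection{The linear data}

\begin{definition}\label{pres}
A \textit{presentation} consists of finite-dimensional real vector spaces $Z,\Sigma,E$, of linear maps
\[
\lambda\colon Z\to\R,\qquad \pi\colon Z\to\Sigma,\qquad P,Q\colon\Sigma\to\End(E),
\]
and of a skew-symmetric bilinear map $\kappa\colon E\times E\to Z$, such that
\begin{gather}
P_\sigma P_\tau=0,\qquad Q_\sigma Q_\tau=0,\qquad Q_\sigma P_\tau+Q_\tau P_\sigma=0,\label{P1}\\
\kappa(P_\sigma a,b)+\kappa(a,Q_\sigma b)=0,\label{P2}
\end{gather}
for all $\sigma,\tau\in\Sigma$ and $a,b\in E$.
\end{definition}

We set $\mu_\sigma:=Q_\sigma-P_\sigma$ for $\sigma\in\Sigma$, and $\mu_z:=\mu_{\pi(z)}$ for $z\in Z$. Since $\kappa$ is skew-symmetric, \eqref{P2} also holds with $P$ and $Q$ exchanged. Together with \eqref{P1}, this yields
\begin{equation}\label{mu}
Q_\sigma\mu_\tau=\mu_\tau P_\sigma,\qquad \kappa(\mu_\sigma a,b)=\kappa(a,\mu_\sigma b).
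\end{equation}

\begin{remark}
Let $P_\sigma^*$ be the derivation induced by $P_\sigma$ on forms. By \eqref{P2} we have $(P_\tau^*\kappa)(a,b)=-\kappa(a,\mu_\tau b)$, and then
\[
(P_\sigma^*P_\tau^*\kappa)(a,b)=\kappa\big(a,(Q_\sigma\mu_\tau-\mu_\tau P_\sigma)b\big).
\]
So if $\kappa$ is non-degenerate, $Q$ is determined by $P$, and the last condition in \eqref{P1} is equivalent, given the other conditions, to the equation $P_\sigma^*P_\tau^*\kappa=0$ from the Introduction.
\end{remark}

\subsection{The Lie algebra of a presentation}

Let $E'$ and $E''$ be two copies of $E$, and denote by $a'\in E'$ and $a''\in E''$ the copies of $a\in E$. We set
\[
V:=Z\oplus\Sigma\oplus E'\oplus E''.
\]
For $z,w\in Z$, $\sigma\in\Sigma$ and $a,b\in E$, we define
\begin{equation}\label{products}
\begin{gathered}
\sigma\cdot a'=(P_\sigma a)',\quad \sigma\cdot a''=(Q_\sigma a)'',\quad
a''\cdot z=\lambda(z)a',\quad a''\cdot\sigma=(\mu_\sigma a)'',\\
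z\circ w=\lambda(z)\pi(w)+\lambda(w)\pi(z)\in\Sigma,\qquad z\circ a'=(\mu_za)'',\\
\{z,a''\}=\lambda(z)a',\qquad \{\sigma,a'\}=(\mu_\sigma a)',\qquad
\{a',b''\}=\{a'',b'\}=\kappa(a,b).
\end{gathered}
\end{equation}
All the other products between summands of $V$ vanish, except for those imposed by the symmetry of $\circ$ and the skew-symmetry of $\{\,,\}$.

We now write out the bracket \eqref{bracket}. Split $\g=\kk\oplus W$, where $\kk:=(Z\oplus\Sigma)\otimes\HH$, and where $W:=(E'\oplus E'')\otimes\HH$ is graded by
\[
W_0:=E'',\qquad W_1:=E'\otimes\R^3,\qquad W_2:=E''\otimes\R^3,\qquad W_3:=E'.
\]
The only non-zero brackets inside $\kk$ are
\begin{equation}\label{kk}
[ze,wf]=(z\circ w)(e\times f),
\end{equation}
so $\kk$ is a Lie algebra, nilpotent of step at most $2$. For $x\in\kk$, the operator $\rho(x):=[x,\cdot\,]$ maps $W$ to itself, according to the table
\begin{equation}\label{table}
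\begin{array}{c|cccc}
 & a''\in W_0 & a'f\in W_1 & a''f\in W_2 & a'\in W_3\\ \hline
\rho(z) & 0&0&0&0\\
\rho(\sigma) & (P_\sigma a)'' & (P_\sigma a)'f & (Q_\sigma a)''f & (Q_\sigma a)'\\
\rho(ze) & -\lambda(z)a'e & (\mu_za)''(e\times f) & \lambda(z)\ip ef a' & 0\\
\rho(\sigma e) & -(\mu_\sigma a)''e & \ip ef(\mu_\sigma a)' & 0&0
\end{array}
\end{equation}
Here we used $[z,a'']=-\lambda(z)a'+\lambda(z)a'=0$, as well as $[\sigma,a'']=(Q_\sigma a-\mu_\sigma a)''$ and $[\sigma,a']=(P_\sigma a+\mu_\sigma a)'$. The operators $\rho(\sigma)$, $\rho(ze)$ and $\rho(\sigma e)$ have degrees $0$, $1$ and $2$ respectively.

Finally, the bracket restricts to a $2$-form $F\colon W\times W\to Z$. It vanishes on $W_i\times W_j$ unless $i+j=3$, and
\begin{equation}\label{F}
F(a'',b')=\kappa(a,b),\qquad F(a'e,b''f)=F(a''e,b'f)=\ip ef\kappa(a,b).
\end{equation}
In particular, the real subspace $Z\subset\g$ is central.

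\begin{lemma}\label{rep}
The map $\rho$ is a representation of $\kk$, and any product of five operators $\rho(x)$ vanishes.
\end{lemma}

\begin{proof}
By \eqref{P1}, $\rho(\sigma)\rho(\tau)=0$. The operator $\rho(\sigma)$ acts by $P_\sigma$ on $W_0\oplus W_1$ and by $Q_\sigma$ on $W_2\oplus W_3$. Hence the first identity in \eqref{mu} shows that it commutes with $\rho(ze)$ and with $\rho(\tau e)$.

The commutator $[\rho(ze),\rho(wf)]$ has degree $2$, so it vanishes on $W_2\oplus W_3$. On $W_0$ and $W_1$ it acts by
\begin{align*}
a''&\longmapsto-\lambda(w)(\mu_za)''(e\times f)+\lambda(z)(\mu_wa)''(f\times e)
=-(\mu_{z\circ w}a)''(e\times f),\\
a'g&\longmapsto\lambda(z)\ip{e}{f\times g}(\mu_wa)'-\lambda(w)\ip{f}{e\times g}(\mu_za)'
=\ip{e\times f}{g}(\mu_{z\circ w}a)'.
\end{align*}
It thus equals $\rho\big((z\circ w)(e\times f)\big)$, in agreement with \eqref{kk}.

The commutator $[\rho(ze),\rho(\sigma f)]$ has degree $3$, and it maps $a''\in W_0$ to
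\[
-\lambda(z)\ip ef(\mu_\sigma a)'+\lambda(z)\ip fe(\mu_\sigma a)'=0.
\]
The commutator $[\rho(\sigma e),\rho(\tau f)]$ has degree $4$, so it vanishes too. This proves that $\rho$ is a representation.

In a product of five operators from the table, either two factors are of the form $\rho(\sigma)$, and can be moved next to each other, or the total degree is at least $4$. In both cases the product is zero.
\end{proof}

\begin{lemma}\label{inv}
For all $x\in\kk$ and $y_1,y_2\in W$, we have $F(\rho(x)y_1,y_2)+F(y_1,\rho(x)y_2)=0$.
\end{lemma}

\begin{proof}
The left-hand side is skew-symmetric in $y_1,y_2$. It is enough to consider homogeneous $x,y_1,y_2$ whose degrees add up to $3$.

For $x=\sigma$, the pairs $(a'',b')$ and $(a'e,b''f)$ both give a multiple of $\kappa(P_\sigma a,b)+\kappa(a,Q_\sigma b)$, which vanishes by \eqref{P2}.

For $x=ze$, the pairs $(a'',b''f)$ and $(a'f,b'g)$ give respectively
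\[
\lambda(z)\ip ef\big(-\kappa(a,b)+\kappa(a,b)\big)
\quad\text{and}\quad
\ip{e\times f}{g}\big(\kappa(\mu_za,b)-\kappa(a,\mu_zb)\big).
\]
For $x=\sigma e$, the pair $(a'',b'f)$ gives
\[
\ip ef\big(-\kappa(\mu_\sigma a,b)+\kappa(a,\mu_\sigma b)\big).
\]
All these expressions vanish, by the second identity in \eqref{mu}.
\end{proof}

\begin{proposition}\label{lie}
For every presentation, the products \eqref{products} define a nilpotent hypercomplex Lie algebra $\g$ of quaternionic dimension
\[
n=\dim Z+\dim\Sigma+2\dim E .
\]
Moreover, $\tr N_u=0$ for all $u\in V$.
\end{proposition}

\begin{proof}
We check the Jacobi identity according to the number of arguments in $W$, the other ones being in $\kk$. With no argument in $W$, it holds by \eqref{kk}. With one, it is Lemma \ref{rep}. With two, it is Lemma \ref{inv}, since $F$ takes values in the central subspace $Z$. With three, each term vanishes, again because $Z$ is central. By Lemma \ref{obata}, $\g$ is a hypercomplex Lie algebra.

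The quotient $\g/Z$ is the semidirect product of the nilpotent Lie algebra $\kk/Z$ with the abelian ideal $W$. It is nilpotent by Lemma \ref{rep}, and hence so is $\g$.

For $u\in E'\oplus E''$, the operator $N_u$ exchanges $Z\oplus\Sigma$ and $E'\oplus E''$. The operator $N_z$ maps $Z$ to $\Sigma$, vanishes on $\Sigma$, and exchanges $E'$ and $E''$. So these operators are trace-free. Finally, $N_\sigma$ vanishes on $Z\oplus\Sigma$, and acts as $\frac12(P_\sigma+Q_\sigma)$ on $E'$ and as $Q_\sigma$ on $E''$. Its trace is zero because $P_\sigma$ and $Q_\sigma$ are nilpotent.
\end{proof}

\section{The holonomy of the Obata connection}\label{secHol}

Given a presentation, we consider the real $2$-form $\omega:=\lambda\circ\kappa$ on $E$. A bilinear map is called \textit{non-degenerate} if its left and right kernels are zero.

\begin{definition}\label{full}
A presentation is \textit{full} if:
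\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $\lambda\neq0$, $\pi$ is surjective, and $\ker\lambda\cap\ker\pi=0$;
\item\label{F2} the images of the $\mu_\sigma$, $\sigma\in\Sigma$, span $E$;
\item\label{F3} $\kappa$ is non-degenerate and its values span $Z$;
\item\label{F4} for every $\sigma\ne0$, the bilinear form $\omega(\mu_\sigma\cdot,\cdot)$ is not zero.
\end{enumerate}
\end{definition}

For the rest of this section we fix a full presentation. By \ref{F1}--\ref{F3}, the spaces $Z$, $E$ and $\Sigma$ are non-zero, so $\omega\neq0$ by \ref{F4}. We also fix $z_0\in Z$ with $\lambda(z_0)=1$. Then
\begin{equation}\label{z0}
z_0\circ z_0=2\pi(z_0),\qquad z_0\circ z=\pi(z)\quad\text{for }z\in\ker\lambda,
\end{equation}
so the products $z\circ w$ span $\Sigma$.

\begin{lemma}\label{perfect}
We have $\HH[\g,\g]=\g$.
\end{lemma}

\begin{proof}
The derived algebra contains $Z$ by \eqref{F} and \ref{F3}, and it contains $\Sigma\otimes\R^3$ by \eqref{kk} and \eqref{z0}. By the first column of \eqref{table} and \ref{F2}, it also contains $E'\otimes\R^3$ and $E''\otimes\R^3$. These subspaces span $\g$ over $\HH$.
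\end{proof}

We turn to the Jordan algebra $\M$. For $v=z+\sigma+a'+b''\in V$, $w\in Z$ and $c\in E$, equations \eqref{MN} and \eqref{products} give
\begin{equation}\label{M}
\begin{aligned}
M_wv&=w\circ z+\lambda(w)b'+(\mu_wa)'',\\
M_{c'}v&=\kappa(c,b)-(\mu_\sigma c)'+(\mu_zc)'',\\
M_{c''}v&=\kappa(c,a)-\lambda(z)c'.
\end{aligned}
\end{equation}
For $c\in E$, define $\omega_c\in V^*$ by $\omega_c(v):=\omega(c,a)$. For $u\in V$ and $\xi\in V^*$, we write $u\otimes\xi$ for the endomorphism $v\mapsto\xi(v)u$.

\begin{lemma}\label{rankone}
For all $a,b\in E$, we have $a'\otimes\omega_b\in\M$.
\end{lemma}

\begin{proof}
Since $\kappa(c,c)=0$, the last line of \eqref{M} gives $M_{c''}^2=-c'\otimes\omega_c$. Thus $R_c:=c'\otimes\omega_c$ belongs to $\M$ for all $c\in E$, and so do
\begin{align*}
R_{a+b}-R_a-R_b&=a'\otimes\omega_b+b'\otimes\omega_a,\\
R_a*R_b&=\omega(a,b)\big(a'\otimes\omega_b-b'\otimes\omega_a\big).
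\end{align*}
This proves the statement when $\omega(a,b)\ne0$. Such pairs $(a,b)$ are dense in $E\times E$, and $\M$ is closed, so the statement holds in general.
\end{proof}

\begin{lemma}\label{irred}
The only $\M$-invariant subspaces of $V$ are $0$ and $V$.
\end{lemma}

\begin{proof}
Let $U\subset V$ be $\M$-invariant. We distinguish two cases.

Assume first that some $\omega_c$ does not vanish on $U$. Then $E'\subset U$ by Lemma \ref{rankone}. The vectors $M_{c''}a'=\kappa(c,a)$ span $Z$ by \ref{F3}, so $Z\subset U$. The vectors $M_wz=w\circ z$ span $\Sigma$ by \eqref{z0}. The vectors $M_wa'=(\mu_wa)''$ span $E''$ by \ref{F1} and \ref{F2}. Hence $U=V$.

Assume now that the $E'$-component of every vector of $U$ lies in the kernel of $\omega$, and let $v=z+\sigma+a'+b''\in U$. Applying this assumption to $M_{c''}v$ for all $c$, we get $\lambda(z)=0$, because $\omega\neq0$. Applying it to $M_{c'}v$ for all $c$, we get $\sigma=0$, by \ref{F4}. So every vector of $U$ has zero $\Sigma$-component. The $\Sigma$-component of $M_{z_0}v$ is $\pi(z)$ by \eqref{z0}, whence $z=0$ by \ref{F1}. So every vector of $U$ has zero $Z$-component as well. The $Z$-components of $M_{c''}v$ and $M_{c'}v$ are $\kappa(c,a)$ and $\kappa(c,b)$. Since they vanish for all $c$, \ref{F3} gives $a=b=0$. Hence $U=0$.
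\end{proof}

\begin{theorem}\label{hol}
Let $\g$ be the nilpotent hypercomplex Lie algebra of a full presentation, and let $G$ be its simply connected Lie group. For every discrete subgroup $\Gamma\subset G$, the holonomy group and the restricted holonomy group of the Obata connection of $\Gamma\backslash G$ are equal to $\SL(n,\HH)$.
\end{theorem}

\begin{proof}
Choose $a,b\in E$ with $\omega(b,a)=1$. The vectors $a'$ and $b'$ are linearly independent, and $\omega_b(a')=1$. By Lemma \ref{rankone}, $\M$ contains $a'\otimes\omega_b$ and $b'\otimes\omega_b$, and by Lemma \ref{irred} it acts irreducibly. Lemma \ref{jordan} in the Appendix then gives $\M=\End(V)$. We conclude by Propositions \ref{lie} and \ref{criterion}.
\end{proof}

\section{Compact examples}\label{secEx}

\subsection{The building blocks}

Let $T:=\R\oplus\R^2$. For $s\in\R^2$, define $p_s,q_s\in\End(T)$ and a non-degenerate bilinear form $k$ on $T$ by
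\begin{gather*}
p_s(t,v):=(0,ts),\qquad q_s(t,v):=(\det(s,v),0),\\
k\big((t,v),(\tilde t,\tilde v)\big):=t\tilde t+\det(v,\tilde v).
\end{gather*}
We have $q_sp_r(t,v)=(t\det(s,r),0)$, and therefore
\begin{equation}\label{pq}
p_sp_r=0,\qquad q_sq_r=0,\qquad q_sp_r+q_rp_s=0.
\end{equation}
For $a=(t,v)$ and $b=(\tilde t,\tilde v)$, we also have
\begin{equation}\label{k}
k(p_sa,b)=t\det(s,\tilde v)=k(a,q_sb),\qquad
k(q_sa,b)=\tilde t\det(s,v)=-k(a,p_sb).
\end{equation}

Let $Z$ be a real vector space, and let $\beta\colon\R^h\times\R^l\to Z$ be bilinear. On
\[
E_\beta:=(T\otimes\R^h)\oplus(T\otimes\R^l),
\]
which has dimension $3(h+l)$, we define
\[
P_s:=(p_s\otimes\id)\oplus(p_s\otimes\id),\qquad
Q_s:=(q_s\otimes\id)\oplus(-q_s\otimes\id).
\]
We let $\kappa$ be the skew-symmetric map which vanishes on each of the two summands and satisfies
\[
\kappa(a\otimes x,b\otimes y)=k(a,b)\,\beta(x,y),\qquad x\in\R^h,\ y\in\R^l.
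\]

\begin{lemma}\label{block}
These maps satisfy \eqref{P1} and \eqref{P2}. Moreover:
\begin{enumerate}[label=(\alph*)]
\item the images of the $\mu_s=Q_s-P_s$, $s\in\R^2$, span $E_\beta$;
\item the values of $\kappa$ and of $\beta$ span the same subspace of $Z$, and $\kappa$ is non-degenerate if $\beta$ is;
\item if $\lambda\in Z^*$ satisfies $\lambda\circ\beta\neq0$, then $\lambda\circ\kappa(\mu_s\cdot,\cdot)\neq0$ for all $s\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation \eqref{P1} follows from \eqref{pq}. Equation \eqref{P2} is trivial when its two arguments lie in the same summand. For the pairs $(a\otimes x,b\otimes y)$ and $(b\otimes y,a\otimes x)$, its left-hand side equals respectively
\[
\big(k(p_sa,b)-k(a,q_sb)\big)\beta(x,y)\quad\text{and}\quad
-\big(k(a,p_sb)+k(q_sa,b)\big)\beta(x,y),
\]
and both vanish by \eqref{k}.

On the two summands, $\mu_s$ is induced by the maps $(t,v)\mapsto(\pm\det(s,v),-ts)$. For each sign, these maps are non-zero when $s\ne0$, and their images span $T$. Together with the non-degeneracy of $k$, this gives (a), (b) and (c).
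\end{proof}

\subsection{Full presentations and lattices}

We call a presentation \textit{rational} if all its maps have rational coefficients in some bases of $Z$, $\Sigma$ and $E$.

\begin{example}\label{ex22}
Let $Z=\Sigma=\R^2$, let $\pi=\id$, and let $\lambda$ be the first coordinate. Take $E=E_\beta$, where $\beta\colon\R\times\R^2\to Z$ is given by $\beta(x,y)=xy$. By Lemma \ref{block}, this is a full rational presentation. Since $\dim E=9$, we have $n=2+2+18=22$.
\end{example}

\begin{example}\label{ex40}
Let $n\ge40$, and write $n=6m+c$ with $m\ge6$ and $4\le c\le9$. Let $\Sigma\subset\R^2\oplus\R^2$ be a rational subspace of dimension $\lfloor c/2\rfloor$ containing the diagonal.
\begin{itemize}
\item If $c$ is even, take $Z=\Sigma$, $\pi=\id$, and any non-zero rational linear form $\lambda$.
\item If $c$ is odd, take $Z=\R\oplus\Sigma$, and let $\lambda$ and $\pi$ be the two projections.
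\end{itemize}
In both cases \ref{F1} holds, $\dim Z+\dim\Sigma=c$, and $2\le\dim Z\le5$.

Write $m-2=h+l$ with $2\le h\le l\le h+1$. We look for bilinear maps $\beta_1\colon\R\times\R\to Z$ and $\beta_2\colon\R^h\times\R^l\to Z$ such that:
\begin{enumerate}
\item $\lambda\circ\beta_1\ne0$ and $\lambda\circ\beta_2\neq0$;
\item the values of $\beta_1$ and $\beta_2$ together span $Z$;
\item $\beta_1$ and $\beta_2$ are non-degenerate.
\end{enumerate}
These are maximal rank conditions, so they are Zariski open in $(\beta_1,\beta_2)$. Each of them can be satisfied. This is clear for (1), and it holds for (2) because $1+hl\ge5$. For (3), choose linearly independent $z_1,z_2\in Z$ and take
\[
\beta_1(x,y)=xy\,z_1,\qquad
\beta_2(x,y)=\sum_{i=1}^h x_i\,(y_i\,z_1+y_{i+l-h}\,z_2).
\]
Consequently, some pair $(\beta_1,\beta_2)$ with rational coefficients satisfies all three conditions.

Let $E:=E_{\beta_1}\oplus E_{\beta_2}$, and let $\kappa$ be the orthogonal sum of the forms of the two blocks. For $\sigma=(s_1,s_2)\in\Sigma$, set $P_\sigma:=P_{s_1}\oplus P_{s_2}$ and $Q_\sigma:=Q_{s_1}\oplus Q_{s_2}$. By Lemma \ref{block}, this is a rational presentation. Condition \ref{F2} follows from (a), because $\Sigma$ contains the diagonal. Condition \ref{F3} follows from (b), (2) and (3). Condition \ref{F4} follows from (c) and (1), applied to a block with $s_j\neq0$. So the presentation is full. Since $\dim E=3m$, its Lie algebra has quaternionic dimension $c+6m=n$.
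\end{example}

\begin{proof}[Proof of the Main Theorem]
Let $\g$ be the nilpotent hypercomplex Lie algebra associated by Proposition \ref{lie} to the presentation in Example \ref{ex22} or Example \ref{ex40}. By \eqref{bracket} and \eqref{products}, it has a basis with rational structure constants. By Malcev's theorem \cite{Ma}, a simply connected nilpotent Lie group whose Lie algebra has such a basis admits a cocompact lattice. This proves \ref{T1}. Item \ref{T2} is Theorem \ref{hol}, and item \ref{T3} is Lemma \ref{perfect}.
\end{proof}

\begin{remark}
We do not claim that the bounds on $n$ are optimal, but some restriction is necessary for nilmanifolds. Indeed, nilpotent hypercomplex Lie algebras of real dimension $8$ have step at most $2$ \cite{DF}, so their holonomy algebra is abelian \cite{ABB}. Our construction also leaves open the existence of simply connected compact manifolds with holonomy $\SL(n,\HH)$.
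\end{remark}

\appendix
\section{A lemma on Jordan algebras}

We prove here the result used in Theorem \ref{hol}. The argument is an application of the classical Peirce decomposition.

\begin{lemma}\label{jordan}
Let $V$ be a finite-dimensional real vector space, and let $\M\subset\End(V)$ be a Jordan subalgebra whose only invariant subspaces are $0$ and $V$. Assume that $\M$ contains $u\otimes\xi$ and $x\otimes\xi$, where $u,x\in V$ are linearly independent and $\xi\in V^*$ satisfies $\xi(u)=1$. Then $\M=\End(V)$.
\end{lemma}

\begin{proof}
Let $V_0:=\ker\xi$ and $p:=u\otimes\xi$. After subtracting from $x$ a multiple of $u$, we may assume that $0\neq x\in V_0$. The splitting $V=\R u\oplus V_0$ gives
\[
\End(V)=\R p\oplus(V_0\oplus V_0^*)\oplus\End(V_0),
\]
where a pair $(y,\eta)\in V_0\oplus V_0^*$ stands for $y\otimes\xi+u\otimes\eta$. The three summands are the eigenspaces of $S\mapsto p*S$ for the eigenvalues $2$, $1$ and $0$. This operator preserves $\M$, so
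\[
\M=\R p\oplus\M_1\oplus\M_0,\qquad \M_1\subset V_0\oplus V_0^*,\quad \M_0\subset\End(V_0).
\]
For $S\in\End(V_0)$, the products are
\begin{align}
S*(y,\eta)&=(Sy,\eta\circ S),\label{j1}\\
(y,\eta)*(\tilde y,\tilde\eta)&=\big(\eta(\tilde y)+\tilde\eta(y)\big)p+y\otimes\tilde\eta+\tilde y\otimes\eta.\label{j2}
\end{align}

Let $Y\subset V_0$ and $H\subset V_0^*$ be the two projections of $\M_1$. By \eqref{j1}, the subspace $\R u\oplus Y$ is $\M$-invariant, so $Y=V_0$. Likewise, the annihilator of $H$ in $V_0$ is preserved by $\M_0$ and killed by $p$ and $\M_1$. It is a proper invariant subspace of $V$, so it vanishes, and $H=V_0^*$.

By assumption, $(x,0)\in\M_1$. Since $H=V_0^*$, equation \eqref{j2} shows that $x\otimes\eta\in\M_0$ for every $\eta\in V_0^*$. Choose $(\tilde y,\tilde\eta)\in\M_1$ with $\tilde\eta(x)=1$. By \eqref{j1},
\[
(x\otimes\eta)*(\tilde y,\tilde\eta)=\big(\eta(\tilde y)x,\ \eta\big)\in\M_1,
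\]
and thus $(0,\eta)\in\M_1$ for every $\eta$. Since $Y=V_0$, we obtain $\M_1=V_0\oplus V_0^*$. Finally, \eqref{j2} applied to $(y,0)$ and $(0,\eta)$ gives $\M_0=\End(V_0)$.
\end{proof}

\end{document}
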